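# Supercuspidal representations of wild covers, types, and a Shimura correspondence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split reductive group over a $p$-adic field whose residue field has more than three elements, and suppose that $p$ does not divide the order of the Weyl group $W$. Let $\bar G$ be a cover of $G$ of arbitrary degree $n$; in particular $p$ may divide $n$. We prove:

1) Every irreducible supercuspidal representation of $\bar G$ is compactly induced, and every Bernstein block of $\bar G$ has a type.

2) If $G$ is almost simple and simply connected, the genuine supercuspidal representations of $\bar G$, of all depths, are classified by explicit data.

3) If moreover $n$ is prime to $|W|$, they are in bijection with the supercuspidal representations of the linear group $G$. This Shimura correspondence multiplies formal degrees by $|n|^{-\dim G/2}$.

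## 1. Introduction

### 1.1. Motivations and objectives

Let $F$ be a finite extension of $\mathbb Q_p$, let $G$ be a split connected reductive group over $F$, and let $\bar G$ be a topological central extension of $G(F)$ by a finite group of order $n$. The cover is *tame* if $p\nmid n$ and *wild* otherwise. A metaplectic group over a number field is wild at the places dividing its degree, so the theory of automorphic forms needs both cases.

We have two objectives. The first is to construct all supercuspidal representations of a wild cover, together with types for all of its Bernstein blocks. The second is to compare these supercuspidal representations with those of a linear group.

### 1.2. Earlier work

For linear groups with $p\nmid |W|$, supercuspidal representations and types were constructed by Yu and Kim–Yu [Yu01, KY17]. Exhaustion is due to Kim and Fintzen [Ki07, Fi21]. A tame cover splits uniquely over every pro-$p$ subgroup, which allows linear methods to be imported; see [Sa04, HW09, GG18, Zo23, Wa24, LZ26].

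A wild cover is already nontrivial on the pro-$p$ radical of a parahoric subgroup, so Yu's construction has no starting point. For covers of $\mathrm{GL}_r$ one has the trace formula [FK86], and for the double cover of $\mathrm{Sp}_{2r}$ one has the Weil representation [TW18].

The closest work to ours is that of Karasiewicz and Takeda [KT25, KT26], which builds on [LS10, Sa12]. They propose to obtain types for wild covers by applying Dat's parahoric induction [Da09] to representations of a covering torus. They carry this out for the analogue of the unramified principal series on simply-laced double covers. They also suggest that the resulting representation of a maximal compact subgroup should lead to supercuspidal representations of minimal depth. We show that, when $p\nmid|W|$, their idea can be developed to reach every block.

### 1.3. Main results

Throughout, $p\nmid |W|$ and the residue field of $F$ has $q>3$ elements.

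Suppose first that $G$ is almost simple and simply connected. Write $n=\nu m$, with $\nu$ a power of $p$ and $p\nmid m$. Let $\tilde G$ and $\dot G$ be the $\nu$-fold and $m$-fold covers.

Consider triples $\mathbf d=(L,\phi,x)$. Here $L$ is a twisted Levi subgroup with anisotropic centre, $\phi$ is a generic character of the pro-$p$ part of $L^{\rm ab}(F)$ (§5.1), and $x$ is a vertex of the building of $L$. To $\mathbf d$ we attach an irreducible representation $\kappa_{\mathbf d}$ of $\tilde L_x\tilde G_{x,0+}$.

**Theorem A** (Theorem 6.6). *Let $\rho$ run over the genuine irreducible cuspidal representations of the finite group $\dot L_x/L_{x,0+}$. Then*
$$(\mathbf d,\rho)\longmapsto \pi(\mathbf d,\rho)=\operatorname{ind}_{\bar L_x\bar G_{x,0+}}^{\bar G}(\kappa_{\mathbf d}\otimes\rho)$$
*is a bijection from conjugacy classes of such pairs onto isomorphism classes of genuine irreducible supercuspidal representations of $\bar G$.*

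The parameters do not involve $\nu$. This gives a Shimura correspondence.

**Theorem B** (Theorem 6.7). *The genuine irreducible supercuspidal representations of $\bar G$ are in bijection with those of the tame cover $\dot G$. If $n$ is prime to $|W|$, they are in bijection with the irreducible supercuspidal representations of $G$. In both cases the formal degree on $\bar G$ is $|n|^{-\dim G/2}$ times that of the corresponding representation.*

The last theorem applies to all split groups and all finite covers, including the Brylinski–Deligne covers [BD01].

**Theorem C** (Theorem 7.1). *Let $\bar G$ be any finite topological central extension of a split connected reductive group. Every irreducible supercuspidal representation of $\bar G$ is compactly induced from an open subgroup that is compact modulo the centre. Every Bernstein block of $\bar G$ has a type.*

Our hypothesis excludes $p=2$, so these theorems do not contain those of [KT25]. We do not compute the Hecke algebras of the types, and we do not prove character identities for the bijection of Theorem B.

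There are two main difficulties.

The first is the construction, since parahoric induction only sees split tori. We apply it over a splitting field of degree prime to $p$, and descend by the Glauberman correspondence. That correspondence was used for linear groups by Bushnell–Henniart and Stevens [BH99, St01].

The second is exhaustion. The inductive argument of [Fi21] is not available in the first layers of the filtration, so we count instead. The map $g\mapsto g^\nu$, which underlies the correspondence of [FK86], shifts large depths by the valuation of $\nu$. This bounds the dimension of a space of elliptic distributions on $\tilde G$ by the corresponding dimension for $G$, and our construction attains the bound. The linear dimension is controlled by results of Waldspurger [Wa18] and by the preprint [DF26] of Dat and Fintzen. These inputs are stated in §6.1.

§2 contains preliminaries. In §3 we study parahoric induction over the splitting field, and in §4 we descend to $F$. In §5 we construct $\kappa_{\mathbf d}$ and compute its dimension. Exhaustion is proved in §6, and types are constructed in §7.

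### Notation and assumptions

Let $\mathcal O$, $\mathfrak p$, $k$, $\operatorname{val}$ and $|\cdot|$ denote the integers, maximal ideal, residue field, valuation and normalized absolute value of $F$. An $F$-group and its group of $F$-points are denoted by the same letter.

Representations are smooth and complex. For a compact group $H$ with an irreducible representation $\sigma$, we write $\chi_\sigma$ for the character, $e_\sigma$ for the central idempotent, and $e_H$ for the idempotent of the trivial representation.

By *coprime action* we mean the following two facts about a finite group of order prime to $p$ acting on a pro-$p$ group. Taking fixed points is exact, and a compatible action on a homogeneous space has a fixed point.

Until §7, $G$ is almost simple and simply connected. In particular $p$ is odd.

## 2. Preliminaries

### 2.1. Covers

Assume $\mu_n\subset F$, and let $\bar G$ be Matsumoto's $n$-fold cover [Ma69]. Fix a faithful character $\epsilon$ of $\mu_n$. *Genuine* means that $\mu_n$, or its relevant factor, acts by $\epsilon$. By [Mo68], every irreducible representation of a finite cover of $G$ is accounted for by some choice of $n$ and $\epsilon$.

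We have $\bar G=\tilde G\times_G\dot G$. Preimages of subgroups carry the corresponding accent, and unipotent radicals are lifted canonically. Since $\dot G$ splits uniquely over pro-$p$ subgroups, every pro-$p$ subgroup of $\tilde G$ is a subgroup of $\bar G$. For $g\in G$, the element $\tilde g^{\nu}\in\tilde G$ does not depend on the lift $\tilde g$.

Let $Y$ be the cocharacter lattice of a split maximal torus. Let $B$ be the $W$-invariant form on $Y$ for which $d_\alpha=B(\alpha^\vee,\alpha^\vee)/2$ equals $1$ on short coroots. The $d_\alpha$ and the discriminant of $B$ divide a power of $|W|$, so they are prime to $p$. Put
$$w_\alpha(t)=x_\alpha(t)x_{-\alpha}(-1/t)x_\alpha(t),\qquad h_\alpha(t)=w_\alpha(t)w_\alpha(1)^{-1}.$$
With $(\,,)$ the $\nu$-th Hilbert symbol, the following relations hold in $\tilde G$:
$$w_\alpha(t)=w_{-\alpha}(-1/t),\quad h_\alpha(a)h_\alpha(b)=(a,b)^{d_\alpha}h_\alpha(ab),\quad [y(a),y'(b)]=(a,b)^{B(y,y')}.\tag{1}$$

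Fix a finite Galois extension $E/F$, of degree prime to $p$, that splits every maximal $F$-torus of $G$. The compositum of their splitting fields will do. The group $\Gamma=\operatorname{Gal}(E/F)$ is solvable. Since $E$ contains the unramified quadratic extension, $q_E\ge25$.

Define $\tilde G(E)$ using the symbol $(\,,)_E^{1/[E:F]}$. This symbol is $\Gamma$-invariant and restricts to that of $F$. Hence $\Gamma$ acts on $\tilde G(E)$, with fixed points $\tilde G$.

### 2.2. Covering tori

For $F\subseteq F'\subseteq E$, let $\mathcal U=1+\mathfrak p_{F'}$. As in [KT26], let $R\subseteq\mathcal U$ be the radical of the symbol restricted to $\mathcal U$. By class field theory, $R$ consists of the $u$ such that $F'(u^{1/\nu})/F'$ is unramified. Moreover $u\mapsto(u,\varpi)$ is an isomorphism $R/\mathcal U^\nu\cong\mu_\nu$, independent of the uniformizer $\varpi$. Thus $R_{F'}=R_E\cap F'$ and $[\mathcal U:R]=|\nu|_{F'}^{-1}$.

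**Lemma 2.1.** *Let $S$ be a maximal $F$-torus, with cocharacter lattice $Y$.*

1. *The centre of $\tilde S_{0+}$ is the preimage of $(Y\otimes R_E)^\Gamma$, and has index $|\nu|^{-\dim S}$. The analogous statement holds over every $F'$.*
2. *An element of $\tilde S$ is central if and only if its image lies in $S^\nu$.*
3. *Let $\Lambda$ be a $\mathbb Z_p$-module, $X$ the dual of $Y$, and $W'\subseteq W$ a reflection subgroup. The stabilizer in $W'$ of any element of $X\otimes\Lambda$ is a parabolic subgroup of $W'$.*

*Proof.* By (1), the commutator pairing is perfect on $Y\otimes\mathcal U_E/R_E$ and on $Y\otimes E^\times/E^{\times\nu}$. It stays perfect on $\Gamma$-invariants. This gives (2) and the description of the centre. The index follows from $[S_{0+}:S_{0+}^\nu]=|\nu|^{-\dim S}\,|(Y\otimes\mu_\nu)^\Gamma|$ and $R_E/\mathcal U_E^\nu\cong\mu_\nu$.

For (3), let $W''$ be the stabilizer. Averaging gives $(X\otimes\Lambda)^{W''}=X^{W''}\otimes\Lambda$. So $W''$ is the pointwise stabilizer of $X^{W''}$ in $W'$. ∎

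A genuine irreducible representation $\tau$ of $\tilde S_{0+}$ is determined by its central character $\omega_\tau$, and $\chi_\tau$ vanishes off the centre. Since $\nu$ is odd,
$$\tau^\flat(t):=\omega_\tau(\tilde t^{\,\nu})$$
is a character of $S_{0+}$.

### 2.3. Buildings

We use Bruhat–Tits theory and tame descent as in [KP23]. For $x$ in the building $\mathcal B(G)$, let $G_x$ be the parahoric subgroup, $G_{x,r}$ its filtration, and $\mathsf G_x$ its reductive quotient. Put
$$P_x=\tilde G_{x,0+},$$
a pro-$p$ group. For a unipotent radical $U$, put $U_x=U\cap P_x$.

A subscript $E$ denotes the same objects over $E$. Then $P_{x,E}^\Gamma=P_x$. Over $k_E$, the group $\mathsf G_x$ is the identity component of the fixed points of inertia in $\mathsf G_{x,E}$.

A cocharacter $\lambda$ of $G$ defines opposite parabolic subgroups $MU$ and $MU^-$. We say that $\lambda$ is *based at $x$* if $x\in\mathcal B(M)$. It then has a reduction $\bar\lambda$, which is a cocharacter of $\mathsf G_x$. Every cocharacter of $\mathsf G_x$ arises in this way, and every parabolic subgroup of $G$ is defined by a cocharacter based at $x$.

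### 2.4. Parahoric induction

Let $P=UMU^-$ be an Iwahori decomposition of a profinite group. We use the following results from [Da09] and [CMO19, Theorems 2.18 and 2.23].

For $\tau\in\operatorname{Irr}M$, there is a unique $\sigma=i(\tau)\in\operatorname{Irr}P$ on which $e_Ue_\tau e_{U^-}$ is nonzero. It is also the unique irreducible representation such that $\tau$ occurs in both $\sigma^U$ and $\sigma^{U^-}$. In fact $\sigma^{U}\cong\sigma^{U^-}\cong\tau$, and $e_U:\sigma^{U^-}\to\sigma^U$ is bijective.

For the decompositions coming from parabolic subgroups, $i$ is transitive and depends only on the Levi subgroup. Note that $\sigma^{U^-}$ generates $\sigma$ under $U$, and that $\sigma^U$ generates $\sigma$ under $U^-$.

### 2.5. The Glauberman correspondence

Let a finite solvable group $A$, of order prime to $p$, act on a pro-$p$ group $P$. The Glauberman correspondence [Is76, Chapter 13] is a natural bijection $\sigma\mapsto\sigma^{[A]}$ from the $A$-invariant elements of $\operatorname{Irr}P$ onto $\operatorname{Irr}P^A$. It is transitive along normal subgroups of $A$, and compatible with duals and direct products. The representation $\sigma^{[A]}$ occurs in $\sigma|_{P^A}$.

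**Lemma 2.2.** *Let $\sigma\in\operatorname{Irr}P$ be $A$-invariant.*

1. *If $D\subseteq P$ is a closed $A$-stable subgroup and $\dim\sigma^D\le1$, then $\dim(\sigma^{[A]})^{D^A}=\dim\sigma^D$. The same therefore holds for spaces of intertwining maps.*
2. *The correspondence commutes with parahoric induction along $A$-stable Iwahori decompositions.*
3. *There are simple $\mathbb F_p[A]$-subquotients $V_j$ of $P$, and numbers $a_j\in\{0,\frac12,1\}$, such that $\dim\sigma^{[A']}=\prod_j|V_j^{A'}|^{a_j}$ for every subgroup $A'\subseteq A$.*

*Proof.* We may assume that $P$ is finite.

For (1), we may take $A=\langle\gamma\rangle$ of prime order. By [Is76, Theorem 13.6], $\sigma$ has an extension to $P\rtimes A$ whose character at $c\gamma$, for $c\in P^A$, is $\pm\chi_{\sigma^{[A]}}(c)$ with a constant sign. The prime-to-$p$ part of an element of $D\gamma$ is $D$-conjugate to $\gamma$. So conjugation gives a bijection $D\times^{D^A}D^A\gamma\to D\gamma$. Hence the trace of $\gamma$ on $\sigma^D$ is $\pm\dim(\sigma^{[A]})^{D^A}$, which proves (1).

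For (2), apply (1) to the two lines $\operatorname{Hom}_{MU^{\pm}}(\tau,i(\tau))$.

For (3), choose an $A$-stable normal subgroup $P'$ such that $V=P/P'$ is a simple $\mathbb F_p[A]$-module. Choose an $A$-invariant constituent $\sigma'$ of $\sigma|_{P'}$. By [Is76, Theorem 6.18], one of the following holds:

- $\sigma'$ is $P$-invariant and has multiplicity one in $\sigma$;
- $\sigma'$ is $P$-invariant and $\sigma$ is the only irreducible representation above it;
- $\sigma'$ has stabilizer $P'$ and has multiplicity one in $\sigma$.

By (1) and naturality, the same case holds for the $A'$-correspondents. Their dimensions therefore have ratio $|V^{A'}|^a$, with $a=0,\frac12,1$ respectively. Now use induction on $|P|$. ∎

## 3. Parahoric induction over the splitting field

In this section the base field is $E$, and we omit it from the notation.

Let $T$ be a split maximal torus whose apartment contains $x$, and let $\tau$ be a genuine irreducible representation of $\tilde T_{0+}$. Let $i_x\tau$ be its parahoric induction to $P_x$. We call $\sigma=i_x\tau$ a *principal* representation, and $(T,\tau)$ a *frame* of $\sigma$. The same definitions apply to Levi subgroups.

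### 3.1. Two points in one apartment

**Lemma 3.1.** *Let $x,y$ lie in the apartment of $T$. Then $\operatorname{Hom}_{P_x\cap P_y}(i_x\tau,i_y\tau')$ is a line if $\tau\cong\tau'$, and is zero otherwise.*

*Proof.* Put $\sigma=i_x\tau$ and $\sigma'=i_y\tau'$. Choose a Borel subgroup $TU$ with $U_x\subseteq U_y$ and $U^-_y\subseteq U^-_x$. An intertwining map sends $\sigma^{U_x^-}\cong\tau$ to $\sigma'^{\,U^-_y}\cong\tau'$. It is determined by this restriction, because $\sigma^{U_x^-}$ generates $\sigma$ under $U_x$. This gives the upper bound.

If $\tau\cong\tau'$, consider the nonzero measure
$$e_{U_y}e_\tau e_{U^-_x}=(e_{U_y}e_\tau e_{U^-_y})\,e_{U_x^-}=e_{U_y}\,(e_{U_x}e_\tau e_{U^-_x}).$$
It is fixed by $e_{\sigma'}$ on the left and by $e_\sigma$ on the right. So it equals $e_{U_y}e_\tau e_{\sigma'}e_\sigma e_{U_x^-}$, and $e_{\sigma'}e_\sigma\ne0$. Hence $\sigma$ and $\sigma'$ share a constituent on $P_x\cap P_y$. ∎

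### 3.2. Dimensions

For a root $\alpha$, let $M_\alpha\supset T$ be the corresponding Levi subgroup of semisimple rank one. Let $\sigma^\alpha$ be the parahoric induction of $\tau$ to $P_x\cap\tilde M_\alpha$. Put $c_\alpha(x)=\dim\tau/\dim\sigma^\alpha$, and
$$h_{\alpha,b}(u)=w_\alpha(u/b)\,w_\alpha(1/b)^{-1}=(u,b)^{d_\alpha}h_\alpha(u).$$

**Lemma 3.2.** *We have $\dim i_x\tau=\dim\tau\prod_{\alpha>0}c_\alpha(x)^{-1}$, and*
$$c_\alpha(x)=\iint\frac{\chi_\tau\big(h_{\alpha,b}(1+ab)\big)}{\dim\tau}\,da\,db.\tag{2}$$
*The integral is over $x_\alpha(a),x_{-\alpha}(b)\in P_x$, with probability measures.*

*Proof.* Let $\sigma=i_x\tau$, and write $U$ for $U_x$. The operator $e_Ue_{U^-}$ acts on $\sigma^U$ by a scalar $c$. The density of $e_Ue_\tau e_{U^-}$ at the identity is $(\dim\tau)^2$. By Fourier inversion on $P_x$, it is also $\dim\sigma\cdot c\dim\tau$. Thus $c=\dim\tau/\dim\sigma$.

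Take a minimal gallery $U=U_0,\dots,U_l=U^-$. Since $U_j=(U_j\cap U_0)(U_j\cap U_{j+1})$, we have $e_{U_0}\cdots e_{U_l}=e_{U_0}e_{U_l}$. Suppose that $U_j$ and $U_{j+1}$ differ by $\alpha$. By transitivity and the case of rank one, $e_{U_j}e_{U_{j+1}}e_{U_j}=c_\alpha(x)e_{U_j}$ on $\sigma$. Hence $c=\prod c_\alpha(x)$.

Finally, put $u=1+ab$. The two expressions for $w_\alpha$ in (1) give
$$x_\alpha(a)x_{-\alpha}(b)=x_\alpha(u/b)\,w_\alpha(-1/b)\,x_\alpha(1/b)\in U_{-\alpha}\,h_{\alpha,b}(u)\,U_\alpha.$$
Insert this in the middle of $(e_{U_{-\alpha,x}}e_{U_{\alpha,x}})^2$ and take the trace on $\sigma^\alpha$. This yields (2). ∎

Let $\Phi_x$ and $W_x$ be the root system and Weyl group of $\mathsf G_x$. The group $W_x$ acts on the set of $\tau$, because the prime-to-$p$ torsion of $T$ centralizes $\tilde T_{0+}$.

**Lemma 3.3.** *Let $\alpha\in\Phi_x$, and let $x'$ be near $x$ with $\alpha(x'-x)\neq0$. Then*
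$$c_\alpha(x')=q^{-1}c_\alpha(x)+\begin{cases}(1-q^{-1})|\nu|&\text{if }s_\alpha\tau\cong\tau,\\0&\text{otherwise.}\end{cases}\tag{3}$$

*Proof.* By symmetry we may assume that, on passing from $x$ to $x'$, the range of $b$ in (2) grows by index $q$ while that of $a$ is unchanged. For each new $b$, the element $1+ab$ is uniformly distributed in $\mathcal U$. By Lemma 2.1(1), the integral over $a$ is $\int_R\omega_\tau(h_{\alpha,b}(u))\,du$, where $\operatorname{vol}R=|\nu|$.

The element $w_\alpha(1/b)$ lies in $\tilde G_x$ and represents $s_\alpha$. It inverts $h_{\alpha,b}(u)$, because $w_\alpha(t)^2$ is independent of $t$ when $\nu$ is odd. So $h_{\alpha,b}(R)$ is the $(-1)$-eigenspace of $s_\alpha$ on the centre of $\tilde T_{0+}$. As $p$ is odd, $\omega_\tau$ is trivial on this eigenspace exactly when $s_\alpha$ fixes $\tau$. ∎

### 3.3. Stabilizers and intertwining

The genuine central characters of $\tilde T_{0+}$ form a torsor under $X\otimes\operatorname{Hom}(R,\mathbb C^\times)$. By coprime action this torsor has a $W_x$-fixed point. By Lemma 2.1(3), the stabilizer of $\tau$ in $W_x$ is therefore the Weyl group of a Levi subgroup $\mathsf H\subseteq\mathsf G_x$ containing the reduction $\mathsf T$ of $T$.

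Call $x'$ a *polarizing point* for $\sigma=i_x\tau$ if it is near $x$ in the apartment of $T$ and $\Phi_{x'}$ is the root system of $\mathsf H$.

**Proposition 3.4.**

1. *For a polarizing point $x'$, we have $i_{x'}\tau\cong\operatorname{Ind}_{P_x}^{P_{x'}}\sigma$. This representation is invariant under $G_{x'}$.*
2. *The stabilizer of $\sigma$ in $\mathsf G_x(k)$ is $\mathsf H(k)$, and $\mathsf H$ depends only on $\sigma$.*
3. *The frames of $\sigma$ form one orbit under its stabilizer in $G_x$. A split maximal torus whose apartment contains $x$ belongs to a frame if and only if its reduction lies in $\mathsf H$.*

*Proof.* By Lemma 3.1, $i_{x'}\tau$ contains $\sigma$. By Lemmas 3.2 and 3.3, its dimension is $[P_{x'}:P_x]\dim\sigma$. This proves the first assertion.

The group $\mathsf T(k)$ fixes $\sigma$. Let $\alpha$ be a root of $\mathsf H$. Enlarge $P_x\cap\tilde M_\alpha$ by the root group $\mathsf U_\alpha(k)$, which has order $q$. By Lemmas 3.1 and 3.3, the larger group has a representation that contains $\sigma^\alpha$ and has dimension less than $q\dim\sigma^\alpha$. So the stabilizer of $\sigma^\alpha$ in $\mathsf U_\alpha(k)\cong k$ is nontrivial. It is stable under multiplication by squares, so it is all of $k$. By transitivity of parahoric induction, $\mathsf U_\alpha(k)$ fixes $\sigma$. Thus $\mathsf H(k)$ fixes $\sigma$. Applying this at $x'$ completes (1).

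Let $\sigma'$ be principal at $y$, with polarizing point $y'$. Write $\sigma_1$ and $\sigma_1'$ for the induced representations in (1). Mackey's formula gives
$$\dim\operatorname{Hom}_{P_{x'}\cap P_{y'}}(\sigma_1,\sigma'_1)=\sum_{(a,b)}\dim\operatorname{Hom}_{P_x\cap P_y}({}^a\sigma,{}^b\sigma').\tag{4}$$
The sum is over the orbits of $P_{x'}\cap P_{y'}$ on $P_{x'}/P_x\times P_{y'}/P_y$.

Now suppose that $g\in G_x$ fixes $\sigma$. By (4), $g$ intertwines $\sigma_1$. Write $g\in G_{x'}wG_{x'}$ with $w\in W_x$. Then $w$ intertwines $\sigma_1$, so $w\tau\cong\tau$ by Lemma 3.1. Hence $g\in G_{x'}$. The same holds for the opposite polarizing point, so the image of $g$ lies in $\mathsf H(k)$.

If $(T',\tau')$ is another frame, then $\mathsf T'(k)\subseteq\mathsf H(k)$. The connected centre of $\mathsf H$ thus lies in the connected centralizer of $\mathsf T'(k)$, which is $\mathsf T'$. So $\mathsf T'\subseteq\mathsf H$, and the two frames define the same Levi subgroup.

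Part (3) follows. Indeed, the split maximal tori of $\mathsf H$ are conjugate under $\mathsf H(k)$, and their lifts are unique up to conjugation by $P_x$. ∎

**Proposition 3.5.** *Let $\sigma$ and $\sigma'$ be principal representations of $P_x$ and $P_y$.*

1. *If $\operatorname{Hom}_{P_x\cap P_y}(\sigma,\sigma')\ne0$, then $\sigma$ and $\sigma'$ have a common frame.*
2. *Let $Q$ be a parabolic subgroup with unipotent radical $U$. If $\sigma^{U_x}\ne0$, then $\sigma$ has a frame whose torus lies in $Q$.*

*Proof.* We keep the notation of (4). Since $\sigma_1$ is $G_{x'}$-invariant, every split maximal torus whose apartment contains $x'$ belongs to a frame of $\sigma_1$. Such an apartment also contains $x$.

For (1), choose $T$ whose apartment contains $x'$ and $y'$. Write $\sigma_1=i_{x'}\tau$ and $\sigma_1'=i_{y'}\tau'$. By (4) and Lemma 3.1, we have $\tau\cong\tau'$, and only the orbit of $(1,1)$ contributes to (4).

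Now $i_x\tau={}^a\sigma$ and $i_y\tau={}^b\sigma'$ for some $(a,b)$, and these two representations intertwine. So we may take $a=b\in P_{x'}\cap P_{y'}$. The conjugate of $(T,\tau)$ by $a^{-1}$ is a common frame.

For (2), choose $T\subset Q$ whose apartment contains $x'$, and write $\sigma_1=i_{x'}\tau$. By transitivity, $\sigma_1^{U_{x'}}$ is irreducible under $\tilde Q\cap P_{x'}$. This space decomposes according to the orbits of $\tilde Q\cap P_{x'}$ on $P_{x'}/P_x$. The orbit of $a$ contributes exactly when $({}^a\sigma)^{U_x}\ne0$.

Thus only one orbit contributes. Both $\sigma$ and $i_x\tau$ have $U_x$-invariants, so they are conjugate under $\tilde Q\cap P_{x'}$. ∎

## 4. Semisimple representations

### 4.1. Definition and extension

We return to $F$. An irreducible representation $\sigma$ of $P_x$ is *semisimple* if $\sigma=\sigma_E^{[\Gamma]}$ for a $\Gamma$-invariant principal representation $\sigma_E$ of $P_{x,E}$. We use the same definition for Levi subgroups.

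Let $J$ be the stabilizer of $\sigma$ in $G_x$. Let $\mathsf H$ be the Levi subgroup attached to $\sigma_E$, and put $\mathsf J=\mathsf H\cap\mathsf G_x$, a group over $k$. By naturality, $J/G_{x,0+}=\mathsf J(k)$.

The group $\mathsf J$ is open in the fixed points of inertia on $\mathsf H$. So $\mathsf J^\circ$ is reductive and $\pi_0(\mathsf J)$ has order prime to $p$ [DM94, Théorème 1.8]. A cocharacter $\bar\lambda$ of $\mathsf J$ defines subgroups $\mathsf Q(\bar\lambda)=\mathsf M(\bar\lambda)\mathsf U(\bar\lambda)$ of $\mathsf J$.

A cocharacter $\lambda$ of $G$, based at $x$, is *adapted to $\sigma$* if $\bar\lambda$ factors through $\mathsf J$. In that case $M\cap J$ and $U\cap J$ map onto $\mathsf M(\bar\lambda)(k)$ and $\mathsf U(\bar\lambda)(k)$.

**Lemma 4.1.** *Let $\lambda$ be based at $x$.*

1. *The cocharacter $\lambda$ is adapted to $\sigma$ if and only if $\sigma=i(\sigma^M)$ for a semisimple representation $\sigma^M$ of $P_x\cap\tilde M$. Every such $i(\sigma^M)$ is semisimple.*
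2. *Suppose that $\sigma_E$ has a frame whose reduction lies in the parabolic subgroup of $\mathsf G_{x,E}$ defined by $\bar\lambda$. Then some conjugate of $\lambda$ under $U\cap G_x$ is adapted to $\sigma$.*

*Proof.* By Proposition 3.4(3), $\lambda$ is adapted exactly when $\sigma_E$ has a frame in $M_E$. So (1) follows from transitivity and Lemma 2.2(2).

For (2), let $\mathsf N$ be the unipotent radical of the parabolic subgroup in question. It acts freely on the conjugates of $\bar\lambda$. One of the $\mathsf N(k_E)$-conjugates lies in the reduction of the frame, and hence in $\mathsf H$. Since $\mathsf H$ is the centralizer of a torus, those that lie in $\mathsf H$ form a torsor under $(\mathsf H\cap\mathsf N)(k_E)$.

By coprime action, one of them is $\Gamma$-fixed. The conjugating element is then $\Gamma$-fixed, and lifts to $U\cap G_x$. ∎

**Proposition 4.2.** *The representation $\sigma$ has a unique extension $\kappa$ to $\tilde J$ whose determinant has $p$-power order. If $\lambda$ is adapted to $\sigma$, then $U\cap J$ acts trivially on $\kappa^{U_x}$.*

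*Proof.* Let $\lambda$ be adapted and let $u\in U\cap J$. An operator on $\sigma$ that implements conjugation by $u$ preserves $\sigma^{U_x}=\sigma^M$, and commutes there with $P_x\cap\tilde M$. So it is a scalar on $\sigma^{U_x}$. Normalizing these scalars to be $1$ extends $\sigma$ to $(U\cap J)P_x$.

For $\bar\lambda$ regular in $\mathsf J^\circ$, this group is the preimage of a Sylow $p$-subgroup of $\mathsf J(k)$. At the other primes $\sigma$ extends by coprimality. Hence $\sigma$ extends to $\tilde J$ [Is76, 8.16 and 11.31]. Since $\dim\sigma$ is a power of $p$, some twist of the extension has determinant of $p$-power order.

Next, a character of $\mathsf U(\bar\lambda)(k)$ that is invariant under $\mathsf M(\bar\lambda)(k)$ is trivial. Indeed, the relative coroots act on the graded pieces of the relative root groups through squares, and $q>3$.

In particular $\mathsf J(k)$ has no nontrivial character of $p$-power order, which gives uniqueness. The group $U\cap J$ acts on $\kappa^{U_x}$ through such an invariant character, which gives the last assertion. ∎

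Put $\dot{\mathsf J}=\dot J/G_{x,0+}$. The genuine irreducible representations of $\bar J$ that contain $\sigma$ are the $\kappa\otimes\rho$, with $\rho$ a genuine irreducible representation of $\dot{\mathsf J}$.

### 4.2. Cuspidal functions

Call a genuine class function $c$ on $\dot{\mathsf J}$ *cuspidal* if
$$\sum_{u\in\mathsf U(\bar\lambda)(k)}c(gu)=0$$
for every nontrivial cocharacter $\bar\lambda$ of $\mathsf J$ and every $g$ lying over $\mathsf Q(\bar\lambda)(k)$.

Call $\rho$ cuspidal if $\chi_\rho$ is. This means that $\mathsf J^\circ$ has anisotropic connected centre and that $\rho$ is cuspidal in the usual sense.

**Proposition 4.3.** *Let $c$ be cuspidal, and extend $f=\chi_\kappa c$ by zero to $\bar G$.*

1. *For every proper parabolic subgroup $Q=MU$ and every $g\in\bar Q$, we have $\int_Uf(gu)\,du=0$.*
2. *Let $f'=\chi_{\kappa'}c'$, where $\sigma'$ is semisimple at $y$ and $c'$ is any genuine class function. Then $\int\bar ff'=0$ unless $(x,\sigma)=(y,\sigma')$. In that case the integral is $\operatorname{vol}(\bar J)\langle c',c\rangle$.*

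*Proof.* (1) We may assume $g\in\bar J$, and then the integral is over $U\cap J$. Averaging first over $U_x$ replaces $\chi_\kappa$ by the character of $\kappa^{U_x}$.

Suppose that $\kappa^{U_x}\ne0$. By Lemma 2.2(1) and Proposition 3.5(2), $\sigma_E$ has a frame in $Q$. By Lemma 4.1(2), $Q$ is defined by an adapted cocharacter. Now $U\cap J$ acts trivially on $\kappa^{U_x}$, so the integral vanishes by the cuspidality of $c$.

(2) Let $\mathcal V=\operatorname{Hom}_{P_x\cap P_y}(\sigma,\sigma')$, on which $\bar J\cap\bar J'$ acts. Then
$$\int\bar ff'=\int_{\bar J\cap\bar J'}\operatorname{tr}(g\,|\,\mathcal V)\,\overline{c(g)}\,c'(g)\,dg.\tag{5}$$
This settles the case $x=y$. Assume that $x\ne y$ and $\mathcal V\ne0$.

In an apartment containing $x$ and $y$, choose a cocharacter $\lambda$ on which the roots have the same signs as on $y-x$. Then $U\cap G_x\subseteq P_y$ and $U^-\cap G_y\subseteq P_x$. By Lemma 2.2(1) and Proposition 3.5(1), $\sigma_E$ and $\sigma'_E$ have a common frame. Its apartment contains the segment $[x,y]$.

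So Lemma 4.1(2) applies to $\lambda$ at $x$ and to $-\lambda$ at $y$. Each of the two conjugations fixes both points, and does not change the reduction of $\lambda$ at the other point. We may therefore assume that $\lambda$ is adapted to both $\sigma$ and $\sigma'$.

The map $A\mapsto e_{U_y}A$ is injective on $\mathcal V$. This is because the dual of $\sigma'$ is generated under $U^-_y\subseteq P_x$ by its $U_y$-invariants. For $u\in U\cap J\subseteq U_y$, Proposition 4.2 gives
$$e_{U_y}(u\cdot A)=e_{U_y}A\,e_{U_x}\kappa(u)^{-1}=e_{U_y}A.$$
So $U\cap J$ acts trivially on $\mathcal V$. Right translation by $U\cap J$ also leaves $c'$ unchanged.

The image of $J\cap J'$ in $\mathsf J(k)$ lies in $\mathsf Q(\bar\lambda)(k)$. Replacing $g$ by $gu$ in (5) and averaging over $u\in U\cap J$ now gives zero. ∎

### 4.3. Jacquet modules

Call $x\in\mathcal B(M)$ *$M$-generic* if $U^{\pm}\cap G_x\subseteq P_x$. The next proof follows the method of moving along a line in the building used in [MP96] and [Da09].

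**Proposition 4.4.** *Let $\lambda$ be based at $x$, and let $\sigma^M$ be a semisimple representation of $P_x\cap\tilde M$. Let $\pi$ be a genuine representation of $\bar G$.*

1. *If $x$ is $M$-generic, then $e_{U_x}e_{U^-_x}e_{\sigma^M}\pi\to e_{\sigma^M}\pi_U$ is bijective.*
2. *For any $x$, put $\sigma=i(\sigma^M)$ and $\mathcal M=\operatorname{Hom}_{P_x}(\sigma,\pi)$, viewed as a representation of $\dot{\mathsf J}$ by means of $\kappa$. Then $e_{\sigma^M}\pi_U\cong\sigma^M\otimes\mathcal M^{\mathsf U(\bar\lambda)(k)}$ as vector spaces.*

*Proof.* Along the line $x_t=x+t\lambda$, the group $P_{x_t}\cap\tilde M$ is constant, $U_{x_t}$ increases, and $U^-_{x_t}$ decreases. Put $V_t=e_{U_{x_t}}e_{U^-_{x_t}}e_{\sigma^M}\pi$.

For $t<t'$, the operator $e_{U_{x_{t'}}}$ maps $V_t$ into $V_{t'}$. The direct limit is $e_{\sigma^M}\pi_U$, since every vector is fixed by $U^-_{x_t}$ for large $t$. The non-generic values of $t$ are discrete, and $V_t$ is constant between them.

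It therefore suffices to study the map $V_-\to V_+$ between points just before and just after a given point of the line. We may take that point to be $x$. Write $\mathsf U^\pm=\mathsf U(\pm\bar\lambda)(k)$. We have $e_\sigma\pi=\kappa\otimes\mathcal M$, $V_0=\sigma^{U_x}\otimes\mathcal M$, and
$$V_+=e_{U\cap G_x}V_0,\qquad V_-=e_{U_x}e_{U_x^-}e_{\sigma^M}\,e_\sigma e_{U^-\cap G_x}\pi.$$

For $g\in\bar G_x\setminus\bar J$ we have $e_\sigma ge_\sigma=0$. So $e_\sigma e_{U^\pm\cap G_x}e_\sigma$ is a positive multiple of $e_{U^\pm\cap J}e_\sigma$. By Proposition 4.2, the latter acts on $\kappa\otimes\mathcal M$ as $e_{U_x^\pm}\otimes e_{\mathsf U^\pm}$.

The restriction of $\pi$ to $\bar G_x$ is a sum of finite-dimensional unitary representations. For orthogonal projections $e$ and $e'$, the operators $ee'$ and $ee'e$ have the same image, and $e$ is injective on the image of $e'e$. It follows that
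$$V_-=\sigma^{U_x}\otimes\mathcal M^{\mathsf U^-},\qquad e_\sigma:V_+\xrightarrow{\ \sim\ }\sigma^{U_x}\otimes\mathcal M^{\mathsf U^+}.$$
Under these identifications, $V_-\to V_+$ is a positive multiple of $1\otimes e_{\mathsf U^+}$.

By [BD01, 12.11], the preimage of $\mathsf J^\circ(k)$ in $\dot{\mathsf J}$ is a central quotient of the group of $k$-points of a connected reductive group. So $e_{\mathsf U^+}:\mathcal M^{\mathsf U^-}\to\mathcal M^{\mathsf U^+}$ is bijective, by the theorem of Howlett and Lehrer [HL94]. Both assertions follow. ∎

**Theorem 4.5.** *Call $(x,\sigma,\rho)$ a cuspidal triple if $\sigma$ is semisimple and $\rho$ is cuspidal.*

1. *For a cuspidal triple, $\operatorname{ind}_{\bar J}^{\bar G}(\kappa\otimes\rho)$ is irreducible and supercuspidal.*
2. *Two cuspidal triples give isomorphic representations if and only if they are conjugate.*
3. *Every genuine irreducible supercuspidal representation that contains a semisimple representation arises in this way.*

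*Proof.* By Proposition 4.3(2), two representations $\kappa\otimes\rho$ and $\kappa'\otimes\rho'$ intertwine only through elements that conjugate one triple to the other. Parts (1) and (2) follow by the usual Mackey argument.

In (3), the representation contains some $\kappa\otimes\rho$. If $\rho$ were not cuspidal, Lemma 4.1(1) and Proposition 4.4(2) would give a nonzero proper Jacquet module. ∎

## 5. Representations attached to data

### 5.1. Construction

Let $L\subseteq G$ be a twisted Levi subgroup, and let $\phi$ be a character of $L^{\rm ab}(F)_{0+}$, where $L^{\rm ab}=L/L_{\rm der}$. Let $\phi_E=\phi^{1/[E:F]}\circ N_{E/F}$ be its $\Gamma$-invariant extension to $L^{\rm ab}(E)_{0+}$. We pull $\phi_E$ back to the maximal tori of $L_E$.

We call $(L,\phi)$ a *generic pair* if $\phi_E\circ\alpha^\vee$ is nontrivial on $\mathcal U_E$ for every root $\alpha$ outside $L$. Its *depth* is the least $r\geq0$ such that $\phi$ is trivial on $L^{\rm ab}(F)_{r+}$. By Lemma 2.1(3), the stabilizer of $\phi_E$ in $W$ is the Weyl group of $L$. Hence the stabilizer of $(L,\phi)$ in $G$ is $L$.

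A *datum* is a triple $\mathbf d=(L,\phi,x)$, where $(L,\phi)$ is a generic pair and $x$ is the only fixed point of its stabilizer $L_x$ in the extended building of $L$. This forces the centre of $L$ to be anisotropic. When the centre is anisotropic, every vertex qualifies. The other points are needed only for the count in §6.

Choose a maximal $F$-torus $S\subseteq L$ whose apartment over $E$ contains $x$. Let $\mathcal N=W(\mathsf L_{x,E})\rtimes\Gamma$, a group of order prime to $p$.

**Proposition 5.1.** *There is a unique $\mathcal N$-invariant genuine irreducible representation $\tau$ of $\tilde S(E)_{0+}$ with $\tau^\flat=\phi_E$. The semisimple representation*
$$\sigma_{\mathbf d}=(i_x\tau)^{[\Gamma]}$$
*is independent of $S$, and its stabilizer is $J=L_xG_{x,0+}$. If $\sigma_{\mathbf d}\cong\sigma_{\mathbf d'}$ at the same point $x$, then $\mathbf d$ and $\mathbf d'$ are conjugate under $G_{x,0+}$.*

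*Proof.* The group $L(E)_x$ is parahoric, since $L_E$ is a Levi subgroup of a simply connected group. So a nonzero vector in $Y^{\mathcal N}$ would give further $\Gamma$-fixed points near $x$ that are fixed by $L(E)_x$. Hence $Y^{\mathcal N}=0$.

The map $\nu:Y\otimes\mathcal U_E\to Y\otimes R_E$ has kernel and cokernel $Y\otimes\mu_\nu$, which has no nonzero invariants. Its dual is therefore bijective on $\mathcal N$-invariants. By coprime action, an invariant genuine central character exists. So $\tau\mapsto\tau^\flat$ is a bijection between the invariant $\tau$ and the invariant characters of $S(E)_{0+}$. This gives $\tau$.

A reflection that fixes $\tau$ also fixes $\phi_E$, and so belongs to $L$. By Proposition 3.4, $\mathsf H=\mathsf L_{x,E}$. Taking $\Gamma$-fixed points gives $J$.

Any other choice $S'$ is conjugate to $S$ under $L(E)_x$, so it belongs to a frame $(S',\tau')$ of $i_x\tau$. This $\tau'$ satisfies $\tau'^\flat=\phi_E$, and it is invariant because $i_x\tau$ is. So $\sigma_{\mathbf d}$ is independent of $S$.

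Finally, $(L,\phi_E)$ is determined by $(S,\tau^\flat)$. If $\sigma_{\mathbf d}\cong\sigma_{\mathbf d'}$, then Proposition 3.4(3) shows that $(L,\phi_E)$ and $(L',\phi'_E)$ are conjugate under $P_{x,E}$. By coprime action they are conjugate under $P_x$. ∎

Let $\kappa_{\mathbf d}$ be the extension of $\sigma_{\mathbf d}$ given by Proposition 4.2. Here $\dot{\mathsf J}=\dot L_x/L_{x,0+}$, and $\mathsf J^\circ$ is the reductive quotient of $L$ at $x$.

### 5.2. Dimension

A superscript $\circ$ denotes the same objects in the case $\nu=1$.

**Theorem 5.2.** *We have $\dim\sigma_{\mathbf d}=|\nu|^{-\dim G/2}\dim\sigma^\circ_{\mathbf d}$.*

*Proof.* **Reduction to rank one.** Let $\mathsf S$ be the prime-to-$p$ torsion of $S(E)$. For a root $\alpha$, let $\mathsf S_\alpha\subseteq\mathsf S$ be its kernel and $\Gamma_\alpha\subseteq\Gamma$ its stabilizer.

If $\beta\ne\pm\alpha$, the cocharacter $2\beta^\vee-\langle\alpha,\beta^\vee\rangle\alpha^\vee$ is killed by $\alpha$, and its pairing with $\beta$ lies in $\{1,2,3,4\}$. Since $q_E\ge25$, it follows that $\beta$ is nontrivial on $\mathsf S_\alpha$. Also $\alpha$ and $-\alpha$ are not Frobenius conjugate on $\mathsf S$, because $2(p^j+1)<q_E-1$ whenever $p^j<q_E$. So distinct roots define non-isomorphic simple $\mathbb F_p[\mathsf S]$-modules.

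Apply Lemma 2.2(3) to $A=\mathsf S\rtimes\Gamma$ acting on $P_{x,E}$. Each subquotient $V$ decomposes as $V^{\mathsf S}\oplus\bigoplus_\alpha V_\alpha$, and $V^{\mathsf S_\alpha}=V^{\mathsf S}\oplus V_\alpha\oplus V_{-\alpha}$. Hence
$$\Big(\frac{|V^\Gamma|}{|V^{\mathsf S\Gamma}|}\Big)^2=\prod_{\alpha\in\Phi/\Gamma}\frac{|V^{\mathsf S_\alpha\Gamma_\alpha}|}{|V^{\mathsf S\Gamma_\alpha}|}.$$

By Lemma 2.2(2), the correspondents of $i_x\tau$ for $\mathsf S$ and for $\mathsf S_\alpha$ are $\tau$ and $\sigma^\alpha$. By the same lemma, $(\sigma^\alpha)^{[\Gamma_\alpha]}$ is parahorically induced from $\tau^{[\Gamma_\alpha]}$ over $F_\alpha=E^{\Gamma_\alpha}$. Therefore
$$(\dim\sigma_{\mathbf d})^2=(\dim\tau^{[\Gamma]})^2\prod_{\alpha\in\Phi/\Gamma}c_\alpha^{-1},\qquad c_\alpha=\frac{\dim\tau^{[\Gamma_\alpha]}}{\dim(\sigma^\alpha)^{[\Gamma_\alpha]}}.$$
By Lemma 2.1(1), $(\dim\tau^{[\Gamma]})^2=|\nu|^{-\dim S}$. It remains to prove that $c_\alpha=|\nu|_{F_\alpha}\,c_\alpha^\circ$.

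**Rank one.** We work over $F_\alpha$, with its own $q$, $\mathcal U$, $R$, absolute value and normalized valuation $v$. The root subgroup $\mathrm{SL}_2$ is split over this field, and the proofs of (2) and (3) apply without change. In (2) we have $a\in\mathfrak p^i$ and $b\in\mathfrak p^j$, with $i+j\in\{1,2\}$.

The first case of (3) occurs exactly when $\alpha$ is a root of $L$, whatever the value of $\nu$. So (3) reduces us to the case $i+j=1$.

Then $v(b)=j+l$ with probability $(1-q^{-1})q^{-l}$. For such $b$, the element $u=1+ab$ is uniformly distributed in $1+\mathfrak p^{1+l}$. Thus
$$c_\alpha=(1-q^{-1})\int_R\omega_\tau(h_\alpha(u))\sum_{l=0}^{v(u-1)-1}(u,\varpi)^{d_\alpha(j+l)}\,du .$$
For $u\in R$ we have $(u,\varpi)^{v(u-1)}=(u,1-u)=1$. So the sum vanishes unless $u\in\mathcal U^\nu$, and in that case it equals $v(u-1)$.

Substitute $u=s^\nu$. Then $\omega_\tau(h_\alpha(u))=\phi_E(\alpha^\vee(s))$, so the latter character is trivial on $\mu_\nu$. Since $v(s^\nu-1)=\sum_{\zeta\in\mu_\nu}v(\zeta s-1)$, we obtain
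$$c_\alpha=(1-q^{-1})\,|\nu|\int_{\mathcal U}\phi_E(\alpha^\vee(s))\,v(s-1)\,ds=|\nu|\,c_\alpha^\circ.\qquad∎$$

For example, take $\mathbf d=(G,1,x)$ with $x$ hyperspecial. Then $\kappa_{\mathbf d}$ is a genuine representation of $\tilde G_x$ of dimension $|\nu|^{-\dim G/2}$ that stays irreducible on the first congruence subgroup. It is the analogue of the pseudo-spherical representation of [KT25].

## 6. Exhaustion

In §§6.1–6.3 the cover is $\tilde G$. For a datum $\mathbf d$, let $C(\mathbf d)$ be the space of cuspidal class functions on $L_x/L_{x,0+}$.

A test function is *cuspidal* if its orbital integrals vanish at all regular semisimple elements that are not elliptic. We pair distributions with test functions sesquilinearly.

### 6.1. Results from harmonic analysis

We use the following four results.

**(I)** A test function on $G$, or a genuine test function on a cover, whose regular semisimple orbital integrals all vanish is killed by every invariant distribution. The same conclusion holds if it is killed by all irreducible characters [Ka86], [Li12, §5.8].

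**(II)** Let $\pi\in\operatorname{Irr}G$ have depth $s$. Refine the building so that $G_{y,s+}$ is constant on facets, and put
$$f_\pi=\sum_{\mathcal F}(-1)^{\dim\mathcal F}\operatorname{vol}(G_{\mathcal F})^{-1}\,\chi_{\pi^{G_{\mathcal F,s+}}},$$
where $\mathcal F$ runs over the facets in a closed alcove. The character of $\pi'$ takes on $f_\pi$ the value $\mathrm{EP}(\pi,\pi')=\sum_j(-1)^j\dim\operatorname{Ext}^j(\pi,\pi')$ [SS97, BS20]. The $f_\pi$ are cuspidal. They span the cuspidal functions, modulo the functions killed by all invariant distributions [Ka86], [SS97, §III.4].

**(III)** The category of smooth representations of $G$ is a direct product of subcategories attached to pairwise non-conjugate generic pairs $(L,\phi)$. The factor attached to $(L,\phi)$ is equivalent to the depth-zero category of $L$. Its irreducible objects have the depth of $\phi$.

This is the main theorem of [DF26], whose exhaustion statement rests on [Fi21]. There a factor is indexed by a wild inertia parameter together with a class of embeddings. These determine $L$ and $\phi$. The factor is defined by Yu's characters attached to $(L,\phi)$, so it depends only on the conjugacy class of this pair.

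**(IV)** Let $L$ have anisotropic centre, and let $\pi$ be a depth-zero representation of $L$ of finite length. On regular elliptic elements, the character of $\pi$ is a sum of orbital integrals of cuspidal class functions on the groups $L_x/L_{x,0+}$, for points $x$ as in §5.1 [Wa18].

In [Wa18] each of these functions lives on one coset of a parahoric subgroup, which has a single fixed point $x$ in the corresponding facet. Such a coset centralizes no nontrivial central cocharacter of the reductive quotient. So the functions are cuspidal in the sense of §4.2.

Let $N_r$ be the rank of $\mathrm{EP}$ on the span of the irreducible representations of $G$ of depth at most $r$.

**Lemma 6.1.** *We have $N_r\le\sum_{\mathbf d}\dim C(\mathbf d)$, where $\mathbf d$ runs over the finitely many conjugacy classes of data of depth at most $r$.*

*Proof.* By (III), $N_r$ is at most the sum, over classes of generic pairs $(L,\phi)$ of depth at most $r$, of the rank of $\mathrm{EP}$ in depth zero for $L$.

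If the centre of $L$ is not compact, then $\mathrm{EP}$ vanishes. Otherwise it depends only on elliptic character values [SS97, §III.4]. By (IV), its rank is then at most $\sum_x\dim C(L,\phi,x)$, with $x$ taken modulo $L$. Since $L$ is the stabilizer of $(L,\phi)$, no conjugacy class of data is counted twice. ∎

### 6.2. Distributions of bounded depth

Put $v=\operatorname{val}(\nu)$, and let $r$ be large. Then, for all points $y$, the exponential map identifies $\mathfrak g_{y,s}$ with $G_{y,s}$ for $s\ge r/2$.

The cover splits over some open subgroup, and any splitting sends $g^\nu$ to $\tilde g^\nu$. So for large $r$, the formula $\exp Z\mapsto(\widetilde{\exp(Z/\nu)})^{\nu}$ splits the cover over all these $G_{y,s}$. These splittings are compatible with each other, with conjugation, with the unipotent splittings, and with passage to $E$.

Call a genuine test function *deep* if, for some $y$ and some $s>r+v$, it is supported on $\tilde G_y$ and transforms under right translation by a nondegenerate character of $G_{y,s}/G_{y,s+}$. By [MP94], such a character is nontrivial on $G_{y,s}\cap G_{x,(r+v)+}$ for every $x$.

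Let $\mathcal D$ be the space of genuine invariant distributions on $\tilde G$ that kill all deep functions. Let $\mathcal C$ be the space of genuine cuspidal test functions on $\tilde G$.

For $c\in C(\mathbf d)$, put $f_{\mathbf d,c}=\chi_{\kappa_{\mathbf d}}c$. By Proposition 4.3(1) and parabolic descent of orbital integrals, $f_{\mathbf d,c}\in\mathcal C$.

**Lemma 6.2.** *Let $\mathbf d$ have depth at most $r$. Then $D_{\mathbf d,c}=\sum_{g\in G/J}{}^gf_{\mathbf d,c}$ is a well-defined element of $\mathcal D$.*

*Proof.* The elements of $S(E)_{(r+v)+}$ are $\nu$-th powers of elements of $S(E)_{r+}$, so $\tau$ is trivial on them. The group $G(E)_{x,(r+v)+}$ is normal in $P_{x,E}$ and has an Iwahori decomposition, so it acts trivially on $i_x\tau$. Hence $f=f_{\mathbf d,c}$ is invariant under $G_{x,(r+v)+}$. Every conjugate of $f$ is therefore orthogonal to all deep functions.

It remains to show that a test function $\varphi$ is orthogonal to almost all conjugates of $f$. The compact elements form an open and closed set, which is covered by the groups $\tilde G_y$. So we may assume that $\varphi$ is supported on $\tilde G_y$ and bi-invariant under $G_{y,s}$, with $s>r+v$.

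Consider a conjugate of $f$ attached to a point $z$ far from $y$. In a common apartment, choose simple roots for which $y-z$ is dominant. Some simple root takes a value at least $s$ on $y-z$. Let $MU$ be the corresponding maximal parabolic subgroup. Then $U\cap G_z\subseteq G_{y,s}$ and $U^-\cap G_y\subseteq G_{z,s}$, and
$$G_y\cap G_z=(U^-\cap G_y)(M\cap G_y\cap G_z)(U\cap G_z).$$
Integrating first over $U\cap G_z$ gives zero, by Proposition 4.3(1). ∎

### 6.3. The power map

Let $a_1,a_2,\dots$ be the eigenvalues of $\operatorname{Ad}g$, and put
$$\delta(g)=\prod_{i<j}\frac{a_i^\nu-a_j^\nu}{a_i-a_j},\qquad N_g=\sum_{i=0}^{\nu-1}\operatorname{Ad}g^{-i}.$$

Let $g$ lie in an elliptic maximal torus, and suppose that a character $\chi$ of this torus has $\chi(g)=\zeta\in\mu_\nu$. Since $\zeta\in F$, all $\Gamma$-conjugates of $\chi$ take the value $\zeta$ at $g$. Their product is trivial, so $\zeta^{|\Gamma|}=1$, and hence $\zeta=1$. Thus $\delta(g)\neq0$.

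By compactness, there is an integer $C_0$ such that
$$\Omega=\{g\in G\text{ compact}:\operatorname{val}\delta(g)\le C_0\}$$
contains every elliptic maximal torus. The set $\Omega$ is open, closed and invariant under conjugation.

Since $1$ is an eigenvalue of $\operatorname{Ad}g$, we have $\operatorname{val}\det N_g\le C:=C_0+v$ on $\Omega$. So $g\mapsto g^\nu$ is a local diffeomorphism on $\Omega$, with Jacobian $|\det N_g|$.

This map is also proper on $\Omega$. Indeed, work in $\mathcal O[X]$ modulo the characteristic polynomial of $\operatorname{Ad}g$. The powers of $X^\nu$ have determinant $\delta(g)$ with respect to the powers of $X$. So $\delta(g)\operatorname{Ad}g$ is an integral polynomial of bounded degree in $\operatorname{Ad}g^\nu$.

For a test function $f$ on $G$, there is therefore a unique genuine test function $f^\sharp$ on $\tilde G$ such that
$$\int_{\tilde G}\Xi\,\overline{f^\sharp}=\int_\Omega\Xi(\tilde g^\nu)\,\overline{f(g)}\,dg$$
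for every genuine function $\Xi$. The map $f\mapsto f^\sharp$ commutes with conjugation.

**Lemma 6.3.** *Let $r$ be large and let $s>r$. Let $f$ be a class function on $G_y/G_{y,s+}$ in which only nondegenerate characters of $G_{y,s}$ occur. Then $f^\sharp$ is a sum of deep functions.*

*Proof.* The function $f^\sharp$ is a class function on $\tilde G_y$. It suffices to show that every irreducible $\xi$ with $\langle\chi_\xi,f^\sharp\rangle\ne0$ contains a nondegenerate character of $G_{y,s+v}/G_{y,(s+v)+}$.

Let $t\ge s+v$ be minimal such that $\xi$ is trivial on $G_{y,t+}$. For large $r$, the exponential identifies
$$\mathfrak a=\mathfrak g_{y,t-v-C}/\mathfrak g_{y,t+}$$
with an abelian normal subgroup of $\tilde G_y/G_{y,t+}$. Moreover $\Omega\cap G_y$ is a union of cosets of $G_{y,t-v}$.

Decompose $\xi=\bigoplus\xi_\beta$ under $\mathfrak a$. For $g\in\Omega\cap G_y$ and $Z\in\mathfrak g_{y,t-v}$, we have
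$$\chi_\xi\big((\tilde g\exp Z)^\nu\big)=\chi_\xi(\tilde g^\nu\exp N_gZ)=\sum_{\beta\text{ fixed by }g^\nu}\operatorname{tr}(\tilde g^\nu\,|\,\xi_\beta)\,\beta(N_gZ).$$

A character $\beta$ fixed by $g^\nu$ is trivial on
$$(\operatorname{Ad}g^{-\nu}-1)\mathfrak a=(\operatorname{Ad}g^{-1}-1)N_g\mathfrak a.$$
Since $\operatorname{val}\det N_g\le C$, the group $N_g\mathfrak a$ contains the image of $\mathfrak g_{y,t-v}$. So $\beta$ is $g$-invariant on $\mathfrak g_{y,t-v}$, and $\beta(N_gZ)=\beta(\nu Z)$.

Now integrate against $\bar f$, one coset at a time. We find a $\beta$ occurring in $\xi$ such that $Z\mapsto\beta(\nu Z)$ occurs in $f$ as a character of $G_{y,t-v}$.

If $t>s+v$, this character must be trivial. Then $\xi$ is trivial on $G_{y,t}$, which contradicts the minimality of $t$. So $t=s+v$. The character $Z\mapsto\beta(\nu Z)$ is then nondegenerate, and hence so is the restriction of $\beta$ to $G_{y,t}$. ∎

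**Proposition 6.4.** *For large $r$, the pairing between $\mathcal D$ and $\mathcal C$ has rank at most $N_r$.*

*Proof.* For $D\in\mathcal D$, put $D^\flat(f)=D(f^\sharp)$. This is an invariant distribution on $G$.

If $\pi$ has depth $s>r$, then each term of $f_\pi$ satisfies the hypothesis of Lemma 6.3 [MP94, MP96]. So $D^\flat(f_\pi)=0$. Representations of different depths are orthogonal for $\mathrm{EP}$. By (I) and (II), the restrictions of the $D^\flat$ to cuspidal functions therefore span a space of dimension at most $N_r$.

Suppose that $D^\flat$ kills all cuspidal functions, and let $\varphi\in\mathcal C$. We must show that $D(\varphi)=0$. Define $f$ to be zero outside $\Omega$, and on $\Omega$ put
$$f(g)=\frac{\varphi(\tilde g^\nu)\,|\det N_g|}{\#\{g'\in\Omega:g'^\nu=g^\nu\}}.$$
By properness, $f$ is a test function. It is cuspidal, because a regular element $g\in\Omega$ has the same centralizer as $g^\nu$.

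The function $f^\sharp$ is the restriction of $\varphi$ to the preimage of $\{g^\nu:g\in\Omega\}$, an open and closed invariant set. A regular elliptic element outside this set is not a $\nu$-th power in its torus. By Lemma 2.1(2), genuine orbital integrals vanish at such an element.

So all regular semisimple orbital integrals of $\varphi-f^\sharp$ vanish. By (I), $D(\varphi)=D^\flat(f)=0$. ∎

**Corollary 6.5.** *Let $r$ be large. If $D\in\mathcal D$ kills $f_{\mathbf d,c}$ for all data $\mathbf d$ of depth at most $r$ and all $c\in C(\mathbf d)$, then $D$ kills $\mathcal C$.*

*Proof.* Choose one datum in each conjugacy class. By Propositions 4.3(2) and 5.1, $D_{\mathbf d,c}(f_{\mathbf d',c'})$ is zero for $\mathbf d\ne\mathbf d'$. For $\mathbf d=\mathbf d'$ it is a positive multiple of $\langle c,c'\rangle$.

So the $f_{\mathbf d,c}$ span a space of functionals on $\mathcal D$ of dimension $\sum_{\mathbf d}\dim C(\mathbf d)$. By Lemma 6.1 and Proposition 6.4, the functionals given by all of $\mathcal C$ span a space of at most this dimension. The two spaces therefore coincide. ∎

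### 6.4. Classification and the Shimura correspondence

We return to the cover $\bar G$ of arbitrary degree $n=\nu m$.

**Theorem 6.6.** *The map $(\mathbf d,\rho)\mapsto\pi(\mathbf d,\rho)=\operatorname{ind}_{\bar J}^{\bar G}(\kappa_{\mathbf d}\otimes\rho)$, with $\rho$ genuine, irreducible and cuspidal, is a bijection from conjugacy classes of pairs onto isomorphism classes of genuine irreducible supercuspidal representations of $\bar G$.*

A cuspidal $\rho$ can exist only when $x$ is a vertex, so this is Theorem A.

*Proof.* By Theorem 4.5 and Proposition 5.1, it suffices to show that every genuine irreducible supercuspidal representation $\pi$ contains some $\sigma_{\mathbf d}$.

Let $\mathcal T\subset\tilde G$ be the set of topologically unipotent elements. It is open, closed and invariant, and it lifts canonically to $\bar G$. Each $\mathcal T\cap\tilde G_y$ is a union of cosets of $P_y$. Let $D$ be the restriction of the character $\Theta_\pi$ to $\mathcal T$, extended by zero to $\tilde G$.

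Choose a large $r$ such that $\pi$ has nonzero $G_{x,(r+v)+}$-invariants for some $x$. Then $\pi$ contains no nondegenerate character of depth greater than $r+v$. Multiplication by $\mathbf 1_{\mathcal T}$ preserves deep functions, so $D\in\mathcal D$.

Suppose that $\pi$ contains no $\sigma_{\mathbf d}$. The function $\mathbf 1_{\mathcal T}f_{\mathbf d,c}$ is $\sigma_{\mathbf d}$-isotypic under $P_x$, so $D(f_{\mathbf d,c})=0$. By Corollary 6.5, $D$ kills $\mathcal C$. In particular, $\Theta_\pi$ vanishes on the regular elliptic elements of $\mathcal T$.

Let $\varphi$ be a matrix coefficient of $\pi$ with $\varphi(1)\ne0$. It is a cuspidal function. By Schur orthogonality, its regular elliptic orbital integrals are proportional to $\Theta_\pi$. So all regular semisimple orbital integrals of $\varphi\cdot\mathbf 1_{\mu_m\mathcal T}$ vanish. By (I) we get $\varphi(1)=0$, a contradiction. ∎

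Normalize Haar measures so that a subset of $G$ and its preimage in a cover have the same volume.

**Theorem 6.7.** *The map $\pi(\mathbf d,\rho)\mapsto\pi^\circ(\mathbf d,\rho)$ is a bijection between the genuine irreducible supercuspidal representations of $\bar G$ and those of $\dot G$. Their formal degrees satisfy*
$$\deg\pi(\mathbf d,\rho)=|n|^{-\dim G/2}\deg\pi^\circ(\mathbf d,\rho).$$
*If $n$ is prime to $|W|$, there is a bijection with the same property onto the irreducible supercuspidal representations of $G$.*

*Proof.* Apply Theorem 6.6 to $\bar G$ and to $\dot G$. The formal degree of $\pi(\mathbf d,\rho)$ is $\dim\sigma_{\mathbf d}\dim\rho/\operatorname{vol}(J)$. So the formula follows from Theorem 5.2, since $|n|=|\nu|$.

Now let $m$ be prime to $|W|$. The extension $\dot G_x/G_{x,0+}$ of $\mathsf G_x(k)$ splits over the split torus $\mathsf T(k)$, because the tame symbol is trivial on units. Since $q\equiv1\pmod m$, the index of $\mathsf T(k)$ is congruent to $|W_x|$ modulo $m$. This index is prime to $m$, so the extension splits over $\mathsf G_x(k)$.

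Choose one such splitting for each conjugacy class of data. It identifies the genuine cuspidal $\rho$ with the cuspidal representations of $L_x/L_{x,0+}$. Now apply Theorem 6.6 with $n=1$. ∎

## 7. Types

Let $G$ now be any split connected reductive group with $p\nmid|W|$. Let $\bar G$ be any finite topological central extension of it, and fix a character of the kernel.

Let $M$ be a Levi subgroup, and let $M_1,\dots,M_l$ be the almost simple factors of the simply connected cover of $M_{\rm der}$. By [Mo68], a representation of $\bar M$ pulls back to a genuine representation of a Matsumoto cover $\bar M_j$ of each $M_j$. The actions of different $\bar M_j$ commute, because these groups are perfect. We use a single field $E$ for all the factors of all Levi subgroups.

**Theorem 7.1.** *Let $\pi_M$ be an irreducible supercuspidal representation of $\bar M$.*

1. *There is a point $x$ in the reduced building of $M$ such that $\pi_M$ is compactly induced from its stabilizer $\bar M_{[x]}$.*
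2. *The inertial class $[\bar M,\pi_M]_{\bar G}$ has a type $(K,\theta)$ in the sense of [BK98]. Here $K=\bar M_x\bar G_{x,0+}$ for a suitable lift of $x$, and $\theta$ is parahorically induced from $\bar M_x$.*

*Proof.* (1) The images of the $\bar M_j$, together with the centre of $\bar M$, generate a normal subgroup of finite index. So the pullback of $\pi_M$ to $\prod\bar M_j$ is a finite direct sum of tensor products of the representations in Theorem 6.6.

For a point $x=(x_j)$, let $\Lambda_x\subseteq\pi_M$ be the sum of all subspaces isomorphic to some $\bigotimes_j(\kappa_j\otimes\rho_j)$, for cuspidal triples at the points $x_j$. By Proposition 4.3(2) and Mackey's formula, $\pi_M=\bigoplus_x\Lambda_x$.

The adjoint group $M_j^{\rm ad}(F)$ acts on $\tilde M_j(E)$, commuting with $\Gamma$, so it permutes the cuspidal triples. Hence $\bar M$ permutes the $\Lambda_x$. By irreducibility, $\pi_M=\operatorname{ind}_{\bar M_{[x]}}^{\bar M}\Lambda_x$ for any $x$ with $\Lambda_x\ne0$.

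(2) Lift $x$ to an $M$-generic point of the extended building of $M$. Its stabilizer $\bar M_x$ is the maximal compact subgroup of $\bar M_{[x]}$. Let $\theta_M$ be an irreducible constituent of $\Lambda_x|_{\bar M_x}$. By (1) and the Clifford theory argument of [BK98, (5.4)], an irreducible representation of $\bar M$ contains $\theta_M$ if and only if it is an unramified twist of $\pi_M$.

For every parabolic subgroup $MU$, the group $K$ has the Iwahori decomposition $U_x\bar M_xU^-_x$. Put $\theta=i(\theta_M)$. This is independent of $U$. We claim that for every representation $\pi$ of $\bar G$ with the given character on the kernel, the map
$$e_{U_x}e_{U^-_x}e_{\theta_M}\pi\longrightarrow e_{\theta_M}\pi_U\tag{6}$$
is bijective.

Let $G_i$ be an almost simple factor of the simply connected cover of $G_{\rm der}$, and let $M^{(i)}\subseteq G_i$ be the preimage of $M$. Let $Z$ be the connected centre of $M^{(i)}$. Since $p\nmid|W|$, the group $M^{(i)}_{x,0+}$ is the direct product of $Z_{0+}$ and of those $(M_j)_{x,0+}$ that lie in $G_i$. The preimages of these factors commute, and the same holds over $E$.

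Parahoric induction and the Glauberman correspondence respect such products. So the tensor product of semisimple representations of the $(\tilde M_j)_{x,0+}$ with any genuine irreducible representation of $\tilde Z_{0+}$ is semisimple. Hence the restriction of $\theta_M$ to $\tilde M^{(i)}_{x,0+}$ is a sum of semisimple representations. Let $e_i$ be the sum of their idempotents.

Apply Proposition 4.4(1) to each $G_i$ in turn. We obtain an $\bar M_x$-equivariant bijection
$$e_{U_x}e_{U_x^-}\Big(\prod_ie_i\Big)\pi\longrightarrow\Big(\prod_ie_i\Big)\pi_U.$$
Taking $\theta_M$-isotypic parts proves that (6) is bijective.

The source of (6) is nonzero exactly when $\pi$ contains $\theta$. Now let $\pi$ be irreducible. If $\pi$ contains $\theta$, then $\pi_U$ has a subquotient that is an unramified twist of $\pi_M$. So $\pi$ lies in the given inertial class.

Conversely, if $\pi$ lies in this class, then for some $U$ the module $\pi_U$ has such a quotient. So $\pi$ contains $\theta$, by (6). ∎

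In particular, every Bernstein block of $\bar G$ is equivalent to the category of modules over the Hecke algebra of one of these types [BK98, (4.3)].
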